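\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\usepackage[margin=2.5cm]{geometry}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\cP{{\mathcal P}}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SM}{SM}
\newcommand{\MAJ}{\mathrm{MAJ}}
\newcommand{\THR}{\mathrm{THR}}
\newcommand{\ACC}{\mathsf{ACC}^0}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Maximal monomials and simultaneous protocols for majority of majorities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We turn the polynomial that Gordeev constructed for the Erd{\H o}s box problem into a number-on-the-forehead protocol.
As a result, majority of majorities and majority of thresholds, on $n$ blocks of any width $t$, have deterministic simultaneous protocols of cost $O(\log^2 (nt))$ as soon as there are $C \log (nt)$ players, for an absolute constant $C$.
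This disproves the conjecture that these functions, proposed by Babai, G\'al, Kimmel and Lokam, break the $\log n$ barrier.
\end{abstract}

\section{Introduction}

\subsection{Composed functions and the \texorpdfstring{$\log n$}{log n} barrier}

In the \textit{number-on-the-forehead} model of Chandra, Furst and Lipton~\cite{CFL}, $k$ players evaluate a function $F(x_1, \dots, x_k)$.
We call $x_i$ the \textit{input of player $i$}; this player sees all inputs except $x_i$.
In a \textit{simultaneous protocol} each player sends one message to a referee, who sees no inputs and has to announce the value of $F$.
The \textit{cost} is the total length of the messages in the worst case, and $\SM_k(F)$ is the least cost of a deterministic simultaneous protocol for $F$.
All logarithms are binary.

Babai, Nisan and Szegedy~\cite{BNS} proved that the generalized inner product $\sum_{j = 1}^n x_{1j} \cdots x_{kj} \bmod 2$ of $k$ vectors from $\{0,1\}^n$ requires
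\begin{equation}\label{eq:BNS}
\Omega\left( n / 4^k \right)
\end{equation}
bits of communication, even if the players may interact.
Bounds of this kind are trivial for $k \geq \log n$.
The problem of finding an explicit function which stays hard for polylogarithmically many players is known as \textit{the $\log n$ barrier}.
It matters already for simultaneous protocols: by results of H{\aa}stad and Goldmann~\cite{HG} and Beigel and Tarui~\cite{BT}, every function in $\ACC$ has such a protocol of polylogarithmic cost for some polylogarithmic number of players.

Let $x_i = (x_{i1}, \dots, x_{in})$, where $x_{ij} \in \{0,1\}^t$, and call $B_j = (x_{1j}, \dots, x_{kj})$ a \textit{block} of \textit{width} $t$.
For Boolean functions $\varphi$ of $n$ bits and $g$ of $kt$ bits, the \textit{composed function} $\varphi \circ g$ takes the value $\varphi(g(B_1), \dots, g(B_n))$.
A Boolean function is \textit{symmetric} if it depends only on the number of ones in its argument.
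The functions $\MAJ$ on $n$ bits and $\MAJ_t$ on a block are equal to $1$ when at least half of the bits are ones.
The function $\THR^\theta_t$ is equal to $1$ on $B_j$ when $x_{1j} + \dots + x_{kj} \geq \theta$, where $\theta \in \Z$ and the $x_{ij}$ are read as $t$-bit integers.

Babai, G\'al, Kimmel and Lokam~\cite{BGKL} (see also~\cite{BKL}) proposed $\MAJ \circ \MAJ_t$ and $\MAJ \circ \THR^\theta_t$ with large $t$ as candidates for breaking the barrier, and thus for proving that majority is not in $\ACC$.
The conjecture that they do break it is recorded by Hamoudi (see Section 4 in~\cite{Hamoudi}).

To our knowledge, only narrow blocks have been ruled out so far.
For $t = 1$ and $k > 1 + \log n$ there is a simultaneous protocol of cost $O(\log^3 n)$~\cite{BGKL}; see also Grolmusz~\cite{Grolmusz} and Ada, Chattopadhyay, Fawzi and Nguyen~\cite{ACFN}.
Hamoudi~\cite{Hamoudi} achieved polylogarithmic cost for every constant $t$, using $2^{O(2^t)} \log n$ players.
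Chattopadhyay and Saks~\cite{CS} gave a protocol for $k > 1 + 2^t \log (3n)$, which needs either interaction or shared randomness.
For $\MAJ_t$ one can replace $2^t$ by $t + 1$ in these bounds, but the number of players still exceeds $t$.

We show that the conjecture fails for every width.
By Theorem~\ref{thm:main} below, for an absolute constant $C$ and all $k \geq C \log (nt)$,
\begin{equation}\label{eq:main}
\SM_k(\MAJ \circ \MAJ_t) = O\left( \log^2 (nt) \right), \qquad \SM_k(\MAJ \circ \THR^\theta_t) = O\left( \log^2 (nt) \right).
\end{equation}
Moreover, no polynomial-size circuit with two layers of symmetric gates breaks the barrier, even with an extra bottom layer of gates of bounded fan-in (Theorem~\ref{thm:circuits}).

\subsection{Polynomials with a maximal monomial}

A monomial occurring in a polynomial is \textit{maximal} if none of its proper multiples occurs there.
Thus $x_1 \cdots x_r$ is maximal in $f(x_1, \dots, x_r)$ exactly when it is the only monomial of $f$ involving all the variables.
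Laso{\'n}'s version of Combinatorial Nullstellensatz~\cite{Lason} implies that the zero set of such a polynomial over a field contains no $2 \times \dots \times 2$ grid.
Gordeev obtained a lower bound for the Erd{\H o}s box problem by showing that this zero set can still be large.
We need his construction in characteristic $2$ (see Lemma 3.1 in~\cite{Gordeev} and its proof).

\begin{theorem}[Gordeev, 2024]\label{thm:Gordeev}
For $r \geq 2$ put
\[
f(x_1, \dots, x_r) = x_1 \cdots x_r + \sum_{i = 1}^r \prod_{j = 1}^{r - 1} x_{i + j}^{2^r - 2^j},
\]
with indices taken cyclically.
Then for all non-zero $a_2, \dots, a_r \in \F_{2^r}$ the equation $f(a_1, \dots, a_r) = 0$ has exactly $2^{r - 1}$ non-zero solutions $a_1 \in \F_{2^r}$.
\end{theorem}

The reason is that on non-zero arguments $f = a_1 \cdots a_r (1 + \Tr (\prod_{i} a_i^{-2^{i - 1}}))$, where $\Tr$ is the trace to $\F_2$.

Every monomial of $f$ except the first can be evaluated by one of $r$ players.
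So $f$ is a strategy for writing a product as a sum of the players' answers, and it succeeds on the zeros of $f$.
This correspondence between polynomials and strategies was noted by Lunghi et al. (see Appendix B in~\cite{Lunghi}).
In these terms, Theorem~\ref{thm:Gordeev} says that $r$ players succeed about half of the time in a field of size $2^r$.
Our argument rests on this exponential gap between the number of players and the size of the field.

\section{The framework}\label{sec:framework}

Fix an integer $a \geq 1$, and put $Z = \Z / 2^a \Z$ and $K = 2^{32}$.
None of the constants below depends on $a$.
All rings are commutative $Z$-algebras, and $\cP_q \subset Z[T]$ is the set of polynomials of degree less than $q$.
For a non-zero element $z$ of a ring $R$ let $|z| = 2^{-v}$, where $v$ is the largest integer with $z \in 2^v R$, and let $|0| = 0$.
Then $2^{-a} < |z| \leq 1$ for $z \neq 0$, and
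\[
|z + z'| \leq |z| + |z'|, \qquad |z z'| \leq |z| \, |z'|, \qquad |\Lambda(z)| \leq |z|
\]
for every additive map $\Lambda$ between two rings.

A function of $x_1, \dots, x_m$ is \textit{thin in $x_i$} if it takes at most $K$ values whenever all variables other than $x_i$ are fixed.
In other words, player $i$ can write down $K$ candidates for its value.

We call a subset $A$ of a ring $R$ \textit{$(m, \varepsilon)$-split} if the following holds.
For every finite set $J$ and all real weights $w_j \geq 0$, $j \in J$, there are functions $G_1, \dots, G_m, E \colon (A^J)^m \to R^J$ such that each $G_i$ is thin in $x_i$, and for every $x = (x_1, \dots, x_m) \in (A^J)^m$,
\begin{equation}\label{eq:split}
x_1 \cdots x_m = \sum_{i = 1}^m G_i(x) + E(x), \qquad \sum_{j \in J} w_j |E(x)_j| \leq \varepsilon \sum_{j \in J} w_j.
\end{equation}
Here vectors are multiplied coordinatewise.
We stress that thinness bounds the number of values of the whole vector $G_i(x)$, however large $J$ is.
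Taking $G_i = 0$ shows that every set is $(m, 1)$-split.

\begin{lemma}\label{lm:product}
If $A$ is $(m, \varepsilon)$-split and $(m', \varepsilon')$-split, then it is $(m + m', \varepsilon \varepsilon')$-split.
\end{lemma}
\begin{proof}
Denote the variables by $x = (x_1, \dots, x_m)$ and $y = (y_1, \dots, y_{m'})$, and take $G_i$ and $E$ as in~\eqref{eq:split}.
For each $x$ choose a decomposition $y_1 \cdots y_{m'} = \sum_i G^x_i(y) + E^x(y)$ for the weights $w_j |E(x)_j|$.
Then
\[
x_1 \cdots x_m y_1 \cdots y_{m'} = \sum_{i = 1}^m G_i(x) \, y_1 \cdots y_{m'} + \sum_{i = 1}^{m'} E(x) G^x_i(y) + E(x) E^x(y).
\]
The $i$-th term of the first sum is thin in $x_i$.
The $i$-th term of the second sum is thin in $y_i$, since $x$ stays fixed when $y_i$ varies.
Finally,
\[
\sum_j w_j |E(x)_j E^x(y)_j| \leq \sum_j w_j |E(x)_j| \, |E^x(y)_j| \leq \varepsilon' \sum_j w_j |E(x)_j| \leq \varepsilon \varepsilon' \sum_j w_j. \qedhere
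\]
\end{proof}

Let $V$ be a set of players.
A function of the inputs is \textit{$d$-local on $V$} if it is a sum of functions with non-negative integer values, each of which depends on the inputs of at most $d$ players from $V$.
The summands may depend on the inputs of players outside $V$ in any way.
The next lemma converts decompositions into protocols; only the case $d = 1$ is needed for~\eqref{eq:main}.

\begin{lemma}\label{lm:protocol}
Suppose that $\cP_q$ is $(m, 2^{-a} / N)$-split, and let $V$ be a set of $1 + m + \dots + m^d$ players.
Let $Y_1, \dots, Y_N$ be $d$-local on $V$ and take values less than $q$.
Let the maps $g_1, \dots, g_N \colon \Z \to Z$ be determined by the inputs of players outside $V$.
Then $\sum_j g_j(Y_j)$ has a deterministic simultaneous protocol of cost at most $(2Km)^d a$ in which only players from $V$ speak.
\end{lemma}
\begin{proof}
Apply~\eqref{eq:split} with $J = \{1, \dots, N\}$ and unit weights.
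Then $|E(x)_j| \leq 2^{-a}$ for all $j$, so $E = 0$.
Hence
\begin{equation}\label{eq:exact}
P_1 \cdots P_m = \sum_{i = 1}^m G_i(P_1, \dots, P_m)
\end{equation}
for all $P_1, \dots, P_m \in \cP_q^N$, where $G_i$ is thin in $P_i$.

We use induction on $d$.
If $d = 0$, the only player in $V$ knows the answer and sends it.
If $d \geq 1$, divide $V$ into one player $v$ and $m$ groups $V_1, \dots, V_m$ of size $1 + m + \dots + m^{d - 1}$.
Write
\[
Y_j = Y_{0j} + Y_{1j} + \dots + Y_{mj},
\]
where for $i \geq 1$ the function $Y_{ij}$ collects the summands of $Y_j$ that depend on the inputs of exactly $d$ players from $V_i$, and $Y_{0j}$ collects the rest.
For $i \geq 1$ the function $Y_{ij}$ does not depend on the inputs of $V \setminus V_i$, while $Y_{0j}$ is $(d - 1)$-local on every $V_i$.
All these functions take values in $\{0, \dots, q - 1\}$.

Put $P_i = (T^{Y_{i1}}, \dots, T^{Y_{iN}})$ for $1 \leq i \leq m$.
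For a vector $Q \in Z[T]^N$ with coordinates $Q_j = \sum_e Q_{je} T^e$ define
\[
\Lambda(Q) = \sum_{j = 1}^N g_j^Q(Y_{0j}), \qquad \text{where} \quad g_j^Q(y) = \sum_e Q_{je} \, g_j(y + e).
\]
The map $\Lambda$ is additive, so~\eqref{eq:exact} gives
\[
\sum_{j = 1}^N g_j(Y_j) = \Lambda(P_1 \cdots P_m) = \sum_{i = 1}^m \Lambda\big( G_i(P_1, \dots, P_m) \big).
\]

By thinness, the vectors $P_{i'}$ with $i' \neq i$ determine a list of $K$ candidates for $G_i(P_1, \dots, P_m)$.
We order it by a rule fixed in advance, repeating entries if necessary.
This list does not depend on the inputs of $V_i$.
Therefore, if $Q$ is its entry in a given position, then the maps $g_j^Q$ are determined by the inputs of players outside $V_i$, and by induction the group $V_i$ can convey $\Lambda(Q)$ to the referee.
Every group does so for all $K$ positions.

At the same time the player $v$, who knows all of $P_1, \dots, P_m$, sends a position of the true value in each of the $m$ lists.
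The referee adds up the $m$ selected elements of $Z$.
The cost is at most $m (K (2Km)^{d - 1} a + \log K) \leq (2Km)^d a$.
\end{proof}

It remains to show that $\cP_q$ is $(m, \varepsilon)$-split with $m = O(\log (q / \varepsilon))$.
We do this in Section~\ref{sec:construction}.

\section{Construction}\label{sec:construction}

For each $s \geq 1$ choose a monic polynomial $\mu_s \in Z[U]$ of degree $s$ which is irreducible modulo $2$, and put $R_s = Z[U] / (\mu_s)$.
Then $R_s / 2 R_s = \F_{2^s}$.
Since $2$ is nilpotent, every element of $R_s$ with a non-zero residue modulo $2$ is invertible.

\begin{lemma}\label{lm:base}
The ring $R_{16}$ is $(16, 7/9)$-split.
\end{lemma}
\begin{proof}
Let $f$ be the polynomial from Theorem~\ref{thm:Gordeev} for $r = 16$, viewed over $R_{16}$, and let $\Omega$ be a set of representatives of $R_{16} / 2 R_{16}$.
For $u = (u_1, u_2) \in \Omega^2$ put
\[
f_u(x_1, \dots, x_{16}) = f(x_1 + u_1, x_2 + u_2, x_3 + u_2, \dots, x_{16} + u_2).
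\]
The monomial $x_1 \cdots x_{16}$ is still maximal in $f_u$ and has coefficient $1$.
Hence $x_1 \cdots x_{16} = \sum_i L_{u, i} + f_u$, where the polynomial $L_{u, i}$ does not involve $x_i$.

Fix $z \in R_{16}^{16}$ and choose $u$ uniformly at random.
With probability at least $1 - 15 / 2^{16}$, the elements $z_2 + u_2, \dots, z_{16} + u_2$ have non-zero residues.
By Theorem~\ref{thm:Gordeev}, in this case $f_u(z) \in 2 R_{16}$ for at least half of the values of $u_1$.
So $|f_u(z)| \leq 1/2$ with probability greater than $4/9$, and the expectation of $|f_u(z)|$ is at most $7/9$.

Now let $J$ and the weights be given, and evaluate polynomials on vectors coordinatewise.
By averaging, for every $x \in (R_{16}^J)^{16}$ there is $u(x) \in \Omega^2$ such that $E(x) = f_{u(x)}(x)$ satisfies the inequality in~\eqref{eq:split} with $\varepsilon = 7/9$.
The function $G_i(x) = L_{u(x), i}(x)$ depends on $x_i$ only through $u(x)$.
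As $|\Omega^2| = K$, it is thin in $x_i$.
\end{proof}

\begin{lemma}\label{lm:interpolation}
If $R_s$ is $(m, \varepsilon)$-split and $mq \leq 2^s$, then both $\cP_q$ and $R_q$ are $(m, mq\varepsilon)$-split.
\end{lemma}
\begin{proof}
Choose $\alpha_1, \dots, \alpha_{mq} \in R_s$ with distinct residues.
Their differences are invertible, so there are Lagrange polynomials $\ell_\nu \in R_s[T]$ such that $P = \sum_\nu P(\alpha_\nu) \ell_\nu$ whenever $\deg P < mq$.
Let $\pi \colon R_s[T] \to Z[T]$ extract the coefficient of $1$ in the basis $1, U, \dots, U^{s - 1}$.
This map is additive and fixes $Z[T]$.

Given $J$ and the weights, put $\widehat J = J \times \{1, \dots, mq\}$ and give the pair $(j, \nu)$ the weight $w_j$.
For $P \in \cP_q^J$ and $z \in R_s^{\widehat J}$ define $\widehat P \in R_s^{\widehat J}$ and $\Lambda(z) \in Z[T]^J$ by
\[
\widehat P_{j\nu} = P_j(\alpha_\nu), \qquad \Lambda(z)_j = \sum_\nu \pi(z_{j\nu} \ell_\nu).
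\]
A product of $m$ elements of $\cP_q$ has degree less than $mq$.
Taking the decomposition~\eqref{eq:split} for $R_s$ and $\widehat J$, we get for all $P_1, \dots, P_m \in \cP_q^J$
\[
P_1 \cdots P_m = \Lambda(\widehat P_1 \cdots \widehat P_m) = \sum_{i = 1}^m \Lambda(G_i) + \Lambda(E),
\]
where $G_i$ and $E$ are evaluated at $(\widehat P_1, \dots, \widehat P_m)$.
The term $\Lambda(G_i)$ is thin in $P_i$, and
\[
\sum_j w_j |\Lambda(E)_j| \leq \sum_{j, \nu} w_j |E_{j\nu}| \leq mq\varepsilon \sum_j w_j.
\]
This proves the statement for $\cP_q$.
The ring homomorphism $Z[T] \to R_q$, $T \mapsto U$, maps $\cP_q$ bijectively onto $R_q$, and applying it to the decomposition proves the statement for $R_q$.
\end{proof}

Lemma~\ref{lm:interpolation} enlarges the ring at the price of a polynomial factor in the error, while Lemma~\ref{lm:product} squares the error at the price of doubling $m$.
We now alternate between them.

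\begin{lemma}\label{lm:construction}
If $b \geq 1$ and $m \geq 2^{12} (b + \log q)$, then $\cP_q$ is $(m, 2^{-b})$-split.
\end{lemma}
\begin{proof}
For $h \geq 0$ put
\[
m_h = 2^{11 + h}, \qquad s_h = 16 + 2h, \qquad \varepsilon_h = 2^{-2 s_h - 4 - 2^h}.
\]
We show by induction that $R_{s_h}$ is $(m_h, \varepsilon_h)$-split.
For $h = 0$ this follows from Lemmas~\ref{lm:base} and~\ref{lm:product}: we have $m_0 = 16 \cdot 128$ and $(7/9)^3 < 1/2$, so $(7/9)^{128} < 2^{-37} = \varepsilon_0$.
Suppose that the statement holds for $h$.
Since $m_h 2^{5 + h} = 2^{s_h}$, Lemma~\ref{lm:interpolation} shows that
\begin{equation}\label{eq:step}
R_s \text{ is } (m_h, 2^{s_h} \varepsilon_h)\text{-split for every } s \leq 2^{5 + h}.
\end{equation}
This applies to $s = s_{h + 1}$.
As $2 m_h = m_{h + 1}$ and $(2^{s_h} \varepsilon_h)^2 = \varepsilon_{h + 1}$, Lemma~\ref{lm:product} completes the induction.

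Take the least $h \geq 0$ with $2^h \geq b + \log q$, so that $m_h \leq m$, and put $s = 2^{5 + h}$.
Then $\log (m_h q) \leq 11 + h + 2^h \leq s$.
By~\eqref{eq:step} and Lemma~\ref{lm:interpolation}, the set $\cP_q$ is $(m_h, \varepsilon)$-split with
\[
\varepsilon = m_h q \, 2^{s_h} \varepsilon_h \leq q \, 2^{-2^h} \leq 2^{-b}.
\]
If $m > m_h$, we apply Lemma~\ref{lm:product} once more, using that $\cP_q$ is $(m - m_h, 1)$-split.
\end{proof}

Thus the assumption on $\cP_q$ in Lemma~\ref{lm:protocol} holds whenever
\begin{equation}\label{eq:players}
m \geq 2^{12} \big( a + \log (Nq) \big).
\end{equation}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property.
Let $n \geq 2$, $t \geq 1$ and $k \geq C \log (nt)$.
Let $\varphi$ be a symmetric function of $n$ bits, and let $g$ be either a symmetric function of $kt$ bits or $\THR^\theta_t$.
Then
\[
\SM_k(\varphi \circ g) \leq C \log^2 (nt).
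\]
\end{theorem}
\begin{proof}
Put $m = \lceil C_0 \log (nt) \rceil$, where $C_0$ is a large constant, and let $V$ consist of the first $r = m + 1$ players.
It is enough for the referee to learn $\sum_j g(B_j)$.
We reduce this task to Lemma~\ref{lm:protocol} with $d = 1$ and $N, q, 2^a \leq (ntr)^{c}$, where $c$ is an absolute constant independent of $C_0$.
Since $\log (ntr) \leq (2 + \log (C_0 + 2)) \log (nt)$, condition~\eqref{eq:players} then holds for large $C_0$, and the cost is at most $2Kma = O(\log^2 (nt))$.

Suppose that $g$ is symmetric.
Let $Y_j$ be the number of ones in $x_{1j}, \dots, x_{rj}$.
It is $1$-local on $V$, and $g(B_j) = g_j(Y_j)$ for a map $g_j$ determined by the inputs outside $V$.
So we can take $N = n$, $q = rt + 1$ and $a = \lceil \log (n + 1) \rceil$.

Suppose that $g = \THR^\theta_t$.
Fix a block $B_j$, and write $y_i = x_{ij}$ for $1 \leq i \leq r$.
Let $y_0$ be the point of the interval $[-r 2^t, 0]$ nearest to $\sum_{i > r} x_{ij} - \theta$.
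It is determined by the inputs outside $V$, and $g(B_j) = 1$ exactly when $y_0 + \dots + y_r \geq 0$.
Put
\[
\sigma_l = \sum_{i = 0}^r \lfloor y_i / 2^l \rfloor \quad (0 \leq l \leq t), \qquad \gamma_l = \sum_{i = 0}^r \big( \lfloor y_i / 2^{l - 1} \rfloor \bmod 2 \big) \quad (1 \leq l \leq t).
\]
Then $\sigma_{l - 1} = 2 \sigma_l + \gamma_l$ and $0 \leq \gamma_l \leq r + 1$, so $\sigma_l \geq 0$ implies $\sigma_{l - 1} \geq 0$.
Also, $\sigma_t \geq 0$ is equivalent to $y_0 = 0$.
Writing $[\,\cdot\,]$ for the indicator of a condition, we get
\[
g(B_j) = [y_0 = 0] + \sum_{l = 1}^t [\sigma_{l - 1} \geq 0 > \sigma_l] = [y_0 = 0] + \sum_{l = 1}^t \sum_{e = 1}^r [\sigma_l + e = 0] \, [\gamma_l \geq 2e].
\]

Let $p$ run over the first $M = ntr(t + r) + 1$ primes, and define
\begin{equation}\label{eq:W}
W_j = M [y_0 = 0] + \sum_p \sum_{l = 1}^t \sum_{e = 1}^r [\, p \text{ divides } \sigma_l + e \,] \, [\gamma_l \geq 2e].
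\end{equation}
The absolute value of the integer $\sigma_l + e$ is at most $r 2^{t + 1} \leq 2^{t + r}$, so it has at most $t + r$ prime divisors unless it is zero.
Hence $0 \leq W_j - M g(B_j) \leq tr(t + r)$.
For $W = W_1 + \dots + W_n$ this gives
\[
\sum_{j = 1}^n g(B_j) = \lfloor W / M \rfloor, \qquad 0 \leq W < M (n + 1).
\]
It therefore suffices to find $W$ modulo $2^a$ for $a = \lceil \log (M (n + 1)) \rceil$.

For fixed $j$, $p$ and $l$ consider the function
\[
Y = \sum_{i = 1}^r \Big( (r + 1) \big( \lfloor y_i / 2^l \rfloor \bmod p \big) + \big( \lfloor y_i / 2^{l - 1} \rfloor \bmod 2 \big) \Big).
\]
It is $1$-local on $V$ and less than $r (r + 1) p$.
Its quotient and remainder on division by $r + 1$, together with $y_0$, determine $\sigma_l \bmod p$ and $\gamma_l$.
So the sum over $e$ in~\eqref{eq:W} is obtained by applying to $Y$ a map determined by the inputs outside $V$.
The term $M [y_0 = 0]$ has the same form, with a constant map.
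Thus $W$ is a sum of $N = n (Mt + 1)$ terms of the kind allowed in Lemma~\ref{lm:protocol}.
By Chebyshev's bound the $M$-th prime is $O(M \log M)$, so we can take $q = O(r^2 M \log M)$.
\end{proof}

\begin{theorem}\label{thm:circuits}
There is an absolute constant $C$ with the following property.
Let $F$ be computed by a depth-three circuit with $S \geq 2$ wires, whose top two layers consist of symmetric gates and whose bottom layer consists of arbitrary gates of fan-in at most $d$, where $d \geq 1$.
Then for every partition of the variables among $k \geq (C \log S)^d$ players,
\[
\SM_k(F) \leq (C \log S)^{d + 1}.
\]
\end{theorem}
\begin{proof}
Let $N \leq S$ wires enter the top gate.
The $j$-th of them carries a bit $g_j(Y_j)$, where $Y_j \leq S$ is the number of ones entering the corresponding middle gate.
The function $Y_j$ is $d$-local on every set of players, and $\sum_j g_j(Y_j)$ determines $F$.
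Apply Lemma~\ref{lm:protocol} with $q = S + 1$, $a = \lceil \log (S + 1) \rceil$ and the least $m$ satisfying~\eqref{eq:players}.
Then $m = O(\log S)$, and at most $(2m)^d$ players are needed.
\end{proof}

The same decomposition handles the trace of a product in $\F_{2^n}$, for which Ford and G\'al~\cite{FG} proved the lower bound $\Omega(n / 2^k)$.

\begin{corollary}
Let $F(x_1, \dots, x_k) = \Tr(x_1 \cdots x_k)$, where $x_i \in \F_{2^n}$ and $n \geq 2$.
If $k > \lceil 2^{12} \log (2n) \rceil$, then $\SM_k(F) = O(\log n)$.
\end{corollary}
\begin{proof}
Take $a = 1$, so that $R_n = \F_{2^n}$, and $m = \lceil 2^{12} \log (2n) \rceil$.
By Lemma~\ref{lm:construction}, identity~\eqref{eq:exact} holds with $N = 1$ and $q = n$.
Mapping it to $R_n$, we get $x_1 \cdots x_m = G_1 + \dots + G_m$, where $G_i$ is a function of $x_1, \dots, x_m$ which is thin in $x_i$.
Each player $i \leq m$ sends the bit $\Tr(Q x_{m + 1} \cdots x_k)$ for each of the $K$ candidates $Q$ for $G_i$.
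Player $m + 1$ sends the positions of the true values, and the referee adds up the selected bits.
\end{proof}

\section{Concluding remarks}

For $2 \leq t \leq n^{O(1)}$ the number of players in Theorem~\ref{thm:main} is optimal up to a constant factor.
Indeed, choose integers $0 \leq c_i < t$ with $c_1 + \dots + c_k = \lceil kt / 2 \rceil - k$, and encode a bit $z_i$ of player $i$ by a string with $c_i + z_i$ ones.
On such a block $\MAJ_t$ is equal to $z_1 \cdots z_k$.
Use $\lfloor n / 2 \rfloor$ blocks in this way and fill the others with constants.
A binary search over the constants finds the generalized inner product after $O(\log n)$ evaluations of $\MAJ \circ \MAJ_t$.
By~\eqref{eq:BNS}, $\SM_k(\MAJ \circ \MAJ_t) = \Omega(n / (4^k \log n))$, which is $n^{\Omega(1)}$ for $k \leq 0.49 \log n$.
We made no attempt to optimize our constants.

Several steps of the proof have predecessors.
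The identity in Lemma~\ref{lm:product} is an analogue of Grolmusz's telescoping sum~\cite{Grolmusz}.
Random shifts of the variables were used by Chattopadhyay and Saks~\cite{CS}.
Their error term is a product of shifted variables, which is unlikely to vanish unless the number of players is at least of the order of the alphabet size; Gordeev's polynomial removes this restriction.
Evaluation and interpolation, as in Lemma~\ref{lm:interpolation}, is a classical way to multiply polynomials.
Our treatment of $\THR^\theta_t$ follows the known reductions of threshold gates to equations and congruences (see Goldmann, H{\aa}stad and Razborov~\cite{GHR} and Hansen and Podolskii~\cite{HP}).

Our results do not decide whether majority is in $\ACC$.
They show that a communication lower bound for any of the functions above cannot settle this question.
We do not know whether polylogarithmically many players suffice in Theorem~\ref{thm:circuits} when $d$ is polylogarithmic, or when there are three layers of symmetric gates.
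Our method also does not cover the iterated matrix product studied by Raz~\cite{Raz}, since we have no analogue of Theorem~\ref{thm:Gordeev} for matrices.

\end{document}
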